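\documentclass[12pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\done}{\begin{flushright}$\square$\end{flushright}}
\begin{document}

\begin{center}
{\large\textbf{The lattice point discrepancy of every planar convex body is unbounded}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{abstract}
The discrepancy $E(t)=|tK\cap\Z^2|-\area(K)t^2$ is considered for real $t\to\infty$, where $K\subset\R^2$ is a fixed convex body with the origin in its interior. It is proved that $E(t)$ is never bounded, and in fact never $O((\log t)^{1/40})$. No smoothness, curvature or Diophantine condition is imposed, and $K$ is neither translated nor rotated. For every convex polygon the estimate $E(t)=\Omega_{\pm}(\log t)$ is obtained, which is best possible. The proofs rest on a Poisson summation formula showing that the Fourier transform of $E(t)/t$ is positive up to a slowly varying term, and on a study of the coincidences between the frequencies produced by different parts of the boundary.
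\end{abstract}

\vspace{5mm}

\section{Introduction}

Let $K\subset\R^2$ be a convex body. In this paper this always means a compact convex set having the origin as an interior point. The lattice point problem for $K$ asks for the order of magnitude of the discrepancy
\[ E(t)=\left|tK\cap\Z^2\right|-\area(K)t^2 \]
for large real $t$. We always have $E(t)=O(t)$, and this order is attained when the boundary $\partial K$ contains a segment of rational slope. Most work on the problem aims at better upper bounds for special bodies. We shall be concerned with the opposite question: how small can $E(t)$ be, if we are free to choose $K$?

Curvature forces a large discrepancy. By \textbf{Hardy's theorem} \cite{Hardy} we have $E(t)=\Omega(t^{1/2})$ for a disk centered at the origin. More generally, if $\partial K$ is smooth with nowhere vanishing curvature, then
\[ E(t)=\Omega\left(t^{1/2}(\log t)^{1/4}\right), \]
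as shown by Nowak \cite{Nowak}. Results of this kind depend on an asymptotic expansion of the Fourier transform of $K$, which a general convex body does not have.

Polygons can do far better. Hardy and Littlewood \cite{HL1,HL2} and Ostrowski \cite{Ost} counted the lattice points in a right triangle whose hypotenuse has a badly approximable slope with an error of $O(\log t)$. For a quadratic irrational slope, Hardy and Littlewood also showed that this error term cannot be improved. By the same methods,
\begin{equation}\label{upper}
E(t)=O(\log t)
\end{equation}
for every convex polygon all of whose sides have badly approximable slopes; see \cite{Skrig} or \cite[Lemma 3.3]{AG}. \textbf{Khintchine's theorem} \cite{Khin} gives $E(t)=O((\log t)^{1+\varepsilon})$ for almost every rotation of any polygon, and Skriganov \cite{Skrig} obtained $E(t)=O(t^{\varepsilon})$ when the slopes are algebraic irrationals.

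Lower bounds for polygons are more delicate, because the contributions of different sides may cancel. Aggarwal and Gorodnik \cite{AG} recently proved that for almost every linear image of a convex polygon
\[ \frac{E(t)}{\log t\,\log\log t} \]
is unbounded from above and from below. They also treated polygons with a side of rational slope. These results leave room for exceptional polygons in which the sides cancel so well that \eqref{upper} can be improved, and they do not concern bodies with infinitely many sides or with a singular curvature measure.

Lower bounds without exceptions are familiar from the theory of irregularities of distribution, starting with the theorems of van Aardenne-Ehrenfest \cite{vAE}, Roth \cite{Roth} and Schmidt \cite{Schmidt}. Beck \cite{Beck} proved such a bound for the homothetic copies of an arbitrary planar convex body, and Levin \cite{Levin} found the exact order of the discrepancy of algebraic lattices with respect to boxes. In all of these results the test sets depend on at least two parameters. Nothing similar holds for general point sets and the single family $tK$: by placing one point on the boundary of each dilate of integral area we get a set of bounded discrepancy. A lower bound for $E(t)$ must therefore use the arithmetic of $\Z^2$.

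Throughout the paper $|\cdot|$ stands for the Euclidean norm of a vector, the length of an interval or the cardinality of a finite set. We write $f\ll g$ or $g\gg f$ for $f=O(g)$, and $f\asymp g$ if $f\ll g\ll f$. Implied constants may depend on $K$.

\section{Main results}

\subsection{Statement of the problems}\label{section2.1}

We shall answer two questions. Is there a convex body for which $E(t)$ is bounded? Is there a convex polygon for which the estimate \eqref{upper} of Hardy and Littlewood can be improved? The answer to both is negative. We prove that
\[ \begin{split} E(t)&=\Omega\left((\log t)^{1/40}\right)\quad\text{for every convex body,}\\ E(t)&=\Omega_{\pm}(\log t)\qquad\quad\;\text{for every convex polygon.}\end{split} \]
The precise statements are Theorems \ref{theorem4} and \ref{theorem5} in Section \ref{section2.4}. We are not aware of any earlier proof that $E(t)$ is unbounded for all members of either class.

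As $\partial K$ may have corners as well as straight pieces, we first choose a parametrization which treats the two on an equal footing.

\begin{prop}\label{proposition1}
There are Lipschitz maps $x,e:\mathbb{T}\to\R^2$ on a circle $\mathbb{T}$ such that $x(u)$ travels once around $\partial K$ counterclockwise, $e(u)$ is parallel to a supporting line at $x(u)$, and
\[ \det(x,e)=1,\qquad \mathrm{d}x=e\dd s,\qquad \mathrm{d}e=-x\dd\sigma . \]
Here $s$ and $\sigma$ are finite, nonnegative, absolutely continuous measures on $\mathbb{T}$. The $\sigma$-measure of an arc is comparable to the angle by which $e$ turns along it.
\end{prop}

\noindent\textbf{Proof:} Let $z(u)$ be the counterclockwise arc length parametrization of the set of points at distance $1$ from $K$. Let $x(u)$ be the point of $K$ nearest to $z(u)$, and let $\nu=z-x$. Both $x$ and $\nu$ are Lipschitz and move counterclockwise, and $\nu$ is an outer unit normal at $x$. Let $e$ be the vector $\nu/\langle x,\nu\rangle$ rotated by $\pi/2$. Then $\det(x,e)=1$, and $x'$ is almost everywhere a nonnegative multiple of $e$. Differentiating the determinant gives $\det(x,e')=0$. Thus $e'=-\sigma'x$ with $\sigma'=\det(e,e')$, which is $|e|^2$ times the angular speed of $e$.
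\done

For $k\in\R^2$ we shall use the notation
\[ a_k(u)=\langle k,x(u)\rangle,\qquad b_k(u)=\langle k,e(u)\rangle . \]
Then
\begin{equation}\label{ode}
\mathrm{d}a_k=b_k\dd s,\qquad \mathrm{d}b_k=-a_k\dd\sigma,\qquad |a_k|+|b_k|\asymp|k| .
\end{equation}
For a fixed $u$ the points $(a_k,b_k)$, $k\in\Z^2$, form a lattice of covolume $1$, which has $O(1)$ points in any unit square, uniformly in $u$. The latter fact will be used without further mention.

Section \ref{section2.2} contains a Poisson summation formula valid for all convex bodies. In Section \ref{section2.3} it is used to describe the Fourier transform of the discrepancy. The lower bounds are stated in Section \ref{section2.4} and discussed in Section \ref{section2.5}. The remaining proofs are collected in Section \ref{section3}.

\subsection{Poisson summation formula for convex bodies}\label{section2.2}

The Poisson summation formula cannot be applied directly to the characteristic function $\chi_{tK}$. It turns out that an average over $t$ is enough to make it converge absolutely. For a function $\varphi$ on $\R$ let $\hat\varphi(t)=\int_{\R}\varphi(\tau)\exp(-2\pi i\tau t)\dd\tau$.

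\begin{thm}\label{theorem2}
Let $\varphi:\R\to\R$ be an even, compactly supported $C^2$ function with $\hat\varphi(t)=O(t^{-4})$, and let $g(\tau)=(\varphi(0)-\varphi(\tau))/\tau$. Then
\[ \int_0^{\infty}E(t)\hat\varphi(t)\dd t=\frac{1}{8\pi^2}\sum_{k\in\Z^2\setminus\{0\}}\int_{\mathbb{T}}g'(a_k)\dd s , \]
and the series converges absolutely. If $\varphi$ is supported in a sufficiently small neighborhood of $0$, depending only on $K$, then both sides are $O(\max|\varphi|)$.
\end{thm}

Suppose that $K$ is a polygon with no side of rational slope. The vector $e$ is constant on each side. If $e^-$ and $e^+$ are its values before and after a vertex $v$, then $e^+=e^--\kappa_vv$ with some $\kappa_v>0$. Let
\begin{equation}\label{cv}
c_v(k)=\frac{\kappa_v}{\langle k,e^-\rangle\langle k,e^+\rangle}=\frac{1}{\langle k,v\rangle}\left(\frac{1}{\langle k,e^+\rangle}-\frac{1}{\langle k,e^-\rangle}\right),
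\end{equation}
the second form being valid for $\langle k,v\rangle\ne0$. On a side we have $g'(a_k)\dd s=\mathrm{d}g(a_k)/b_k$. Hence for $\varphi(0)=0$ Theorem \ref{theorem2} reads
\begin{equation}\label{vertex}
\int_0^{\infty}E(t)\hat\varphi(t)\dd t=\frac{1}{8\pi^2}\sum_{k\ne0}\sum_vc_v(k)\varphi(\langle k,v\rangle).
\end{equation}
The coefficients \eqref{cv} are those of the known vertex formula for the Fourier transform of a polytope \cite{Brion}. The reading of such a formula as a Fourier expansion in the variable $t$, combined with an average over $t$, appears in Borda \cite[Theorems 3 and 6]{Borda} for simplices and cross-polytopes.

\subsection{The Fourier transform of the discrepancy}\label{section2.3}

The coefficients in \eqref{vertex} have both signs, and the frequencies $\langle k,v\rangle$ of different vertices may coincide. To control the resulting cancellation we integrate once in the frequency variable, which reveals a positive main term.

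\begin{definition}\label{definition1}
If $\int_1^{\infty}E(t)^2t^{-2}\dd t<\infty$, let $H\in L^2(\R)$ be the sine transform
\[ H(\tau)=4\pi\int_0^{\infty}\frac{E(t)-1}{t}\sin(2\pi\tau t)\dd t . \]
\end{definition}

\noindent Note that $E(t)-1=-\area(K)t^2$ for small $t$. Fix a smooth even function $0\le w\le1$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.

\begin{definition}\label{definition2}
For $B\ge1$ let $P$ be the nonnegative measure on $(0,\infty)$ given by
\[ P(I)=\sum_{k\in\Z^2}\int_{\{u\,:\,a_k(u)\in I\}}\frac{w(b_k/B)}{a_k}\dd s . \]
\end{definition}

\noindent For an interval $I$ let $H_I$ be the mean of $H$ on $I$, and let $P_I=P(I)/|I|$.

\begin{thm}\label{theorem3}
Let $\tau>0$. The following hold with implied constants depending only on $K$.
\begin{itemize}
\item[(i)] The contribution of a measurable set $S\subseteq\mathbb{T}$ to $P([\tau,\tau+1])$ is $O(Bs(S)/\tau)$.
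\item[(ii)] If $\int_1^{\infty}E(t)^2t^{-2}\dd t<\infty$, then for any intervals $I,I'\subseteq[\tau,\tau+1]$
\[ H_I-H_{I'}=P_I-P_{I'}+O\left(\frac1B+\frac{B}{\tau^2}\right). \]
\end{itemize}
\end{thm}

To see what $P$ looks like, consider a straight piece of $\partial K$ of $s$-measure $\ell$, and a vector $k$ nearly orthogonal to it. Their contribution to the density of $P$ is essentially a rectangle located at $a_k$, of width $\ell|b_k|$ and height $1/|a_kb_k|$. The continued fraction of the slope supplies infinitely many $k$ for which this height is $\gg1$. By positivity, no other part of the boundary can cancel such a rectangle. Other parts can, however, hide its jumps, by placing many low rectangles next to it in the form of a ramp. Ruling this out is the main difficulty.

\subsection{Statement of the main results}\label{section2.4}

Our result for general convex bodies is the following.

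\begin{thm}\label{theorem4}
For every convex body $K\subset\R^2$ with the origin in its interior
\[ \limsup_{t\to\infty}\frac{|E(t)|}{(\log t)^{1/40}}=\infty . \]
\end{thm}

The proof goes by contradiction. If $E$ is small, then by Plancherel's theorem $H$ has few peaks. A pair of peaks almost determines the part of the boundary which produces them, so $K$ must be very close to a polygon with few sides. Next, if one side repeatedly provides a ramp for another, then the two are related by a rational matrix whose determinant exceeds $1$ in absolute value. These relations cannot form a cycle. Hence some side receives hardly any ramps, and its jumps contradict Plancherel's theorem.

For a polygon a ramp can only consist of a bounded number of steps, and we get the optimal order.

\begin{thm}\label{theorem5}
For every convex polygon $K\subset\R^2$ with the origin in its interior
\[ \limsup_{t\to\infty}\frac{E(t)}{\log t}>0\qquad\text{and}\qquad\liminf_{t\to\infty}\frac{E(t)}{\log t}<0 . \]
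\end{thm}

Here the jumps are added up with the help of a Riesz product. This device goes back to Sidon \cite{Sidon}, and was introduced to discrepancy theory by Hal\'asz \cite{Halasz}.

\subsection{Conclusions}\label{section2.5}

We record some consequences and limitations of these theorems.
\begin{enumerate}
\item By \eqref{upper} and Theorem \ref{theorem5}, the smallest possible order of the discrepancy of a convex polygon is exactly $\log t$. Every convex polygon with badly approximable slopes attains this order in both directions.

\item A linear change of variables extends both theorems to an arbitrary lattice in the plane. In the terminology of \cite{AG}, the discrepancy spectrum of a convex polygon on any scale $o(\log t)$ is therefore $[-\infty,+\infty]$ for every unimodular lattice.

\item Let $t_1\le t_2\le\cdots$ be the values of an arbitrary norm on $\Z^2$, listed with multiplicity, and let $K$ be its unit ball. For $t_n\le t<t_{n+1}$ the number $E(t)$ lies between $n-\area(K)t_{n+1}^2$ and $n-\area(K)t_n^2$. Thus by Theorem \ref{theorem4} there is no norm on the plane for which
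\[ \area(K)t_n^2=n+O\left((\log n)^{1/40}\right). \]

\item It is essential that $t$ runs through the reals. If $0<\alpha<1$ is irrational and $K=[-\alpha,1-\alpha]^2$, then $E(t)=0$ for every positive integer $t$.

\item We do not expect the exponent $1/40$ to be optimal. By \eqref{upper} it cannot be replaced by $1$, but we do not know whether $E(t)=\Omega(\log t)$ for all convex bodies. This does not follow from Theorem \ref{theorem5} by approximation, since the constants in its proof depend on the polygon. We also make no claim about the sign of the large values in Theorem \ref{theorem4}, or about higher dimensions.
\end{enumerate}

\section{Proofs}\label{section3}

The theorems are proved below in the order of their numbering.

\vspace{5mm}

\noindent\textbf{Proof of Theorem \ref{theorem2}:} The function
\[ \Phi(y)=\int_0^{\infty}\hat\varphi(t)\frac{\chi_{tK}(y)+\chi_{tK}(-y)}{2}\dd t \]
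is continuous on $\R^2$ and is $O(|y|^{-3})$. The integral in the theorem equals $\sum_{m\in\Z^2}\Phi(m)-\hat\Phi(0)$. In the coordinates $y=rx(u)$ the area element is $r\dd r\dd s$. Moreover,
\[ \int_0^tr\cos(2\pi ra)\dd r=\frac{\partial}{\partial a}\,\frac{1-\cos(2\pi ta)}{4\pi^2a},\qquad\int_0^{\infty}\hat\varphi(t)\cos(2\pi ta)\dd t=\frac{\varphi(a)}{2}. \]
It follows that $\hat\Phi(k)=\frac{1}{8\pi^2}\int g'(a_k)\dd s$. The Poisson summation formula applies to $\Phi$ as soon as these numbers are absolutely summable.

Let $k\ne0$, and suppose that $b_k(u)\ne0$ whenever $a_k(u)\in\operatorname{supp}\varphi$. We claim that
\begin{equation}\label{parts}
\int_{\mathbb{T}}g'(a_k)\dd s=\int_{\mathbb{T}}\frac{\varphi(a_k)}{b_k^2}\dd\sigma .
\end{equation}
Write $a,b$ for $a_k,b_k$, and $a^*,b^*$ for the same functions of the vector $k$ rotated by $\pi/2$. Then $ab^*-a^*b=|k|^2$. Define
\[ f=\frac{g(a)}{b}-\frac{\varphi(0)b^*}{|k|^2b}\quad\text{where } b\ne0,\qquad f=-\frac{\varphi(0)a^*}{|k|^2a}\quad\text{where } a\notin\operatorname{supp}\varphi\cup\{0\}. \]
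These two open sets cover $\mathbb{T}$, and the formulas agree on their intersection. Thus $f$ is Lipschitz. By \eqref{ode} we have $\mathrm{d}(b^*/b)=|k|^2b^{-2}\dd\sigma$ and $\mathrm{d}(a^*/a)=|k|^2a^{-2}\dd s$, and so $\mathrm{d}f=g'(a)\dd s-\varphi(a)b^{-2}\dd\sigma$ on both sets. This proves \eqref{parts}.

For all but finitely many $k$, the condition $a_k\in\operatorname{supp}\varphi$ implies $|b_k|\gg|k|$. If the support is close enough to $0$, this is true for all $k\ne0$. Finally, for any fixed $C$ the sum of $|k|^{-2}$ over the nonzero $k\in\Z^2$ with $|a_k(u)|\le C$ is bounded uniformly in $u$. Hence \eqref{parts} gives both the absolute convergence and the last assertion of the theorem.
\done

\noindent\textbf{Proof of Theorem \ref{theorem3}:} For each $u$ there are $O(B)$ vectors $k$ with $a_k\in[\tau,\tau+1]$ and $|b_k|\le2B$. This gives (i).

To prove (ii), let $\varphi$ be smooth with compact support in $(0,\infty)$, and put $g(y)=-\varphi(y)/y$. Let $\varphi_0(y)=\varphi(y)+\varphi(-y)$. Since $\int_0^{\infty}\hat\varphi_0=0$, Definition \ref{definition1}, Theorem \ref{theorem2} and the symmetry $k\mapsto-k$ yield
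\[ -\int_0^{\infty}H(y)\varphi'(y)\dd y=4\pi^2\int_0^{\infty}E(t)\hat\varphi_0(t)\dd t=\sum_{k\ne0}\int_{\mathbb{T}}g'(a_k)\dd s . \]
Split each integral according to $1=w(b_k/B)+b_kv(b_k)$, where $v(b)=(1-w(b/B))/b$. The first parts add up to
\[ \int_0^{\infty}yg'(y)\dd P(y)=\int_0^{\infty}\left(-\varphi'(y)+\frac{\varphi(y)}{y}\right)\mathrm{d}P(y). \]
In the second parts we integrate by parts using \eqref{ode}:
\[ \int_{\mathbb{T}}g'(a_k)b_kv(b_k)\dd s=\int_{\mathbb{T}}g(a_k)a_kv'(b_k)\dd\sigma=-\int_{\mathbb{T}}\varphi(a_k)v'(b_k)\dd\sigma . \]
We conclude that the distributional derivative of $H-P$ on $(0,\infty)$ is a measure. As $v'(b)\ll(B^2+b^2)^{-1}$, its total variation on $[\tau,\tau+1]$ is
\[ \ll\frac{P([\tau,\tau+1])}{\tau}+\int_{\mathbb{T}}\sum_{k\,:\,a_k\in[\tau,\tau+1]}\frac{1}{B^2+b_k^2}\dd\sigma\ll\frac{B}{\tau^2}+\frac1B . \]
Thus $H-P$ is a function whose oscillation on $[\tau,\tau+1]$ obeys the same bound.
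\done

\noindent\textbf{Proof of Theorem \ref{theorem4}:} Suppose to the contrary that $E(t)\ll(\log(2+t))^{1/40}$. We fix a large constant $B$ depending only on $K$. Its size matters in Lemmas \ref{lemma7} and \ref{lemma9}, where the error in Theorem \ref{theorem3} (ii) has to be small compared to two positive constants $c_1,c_2$ which do not depend on $B$. Let $L$ be a sufficiently large integer, and let $M=L^{1/20}$. The notation $o(\cdot)$ refers to $L\to\infty$.

We first bound the oscillation of $H$. The letter $h$ will denote a power of $2$ in $[2^{-20L},1]$. For $|\eta|\le2h$, Plancherel's theorem gives
\begin{equation}\label{planch}
\int_{\R}|H(\tau+\eta)-H(\tau)|^2\dd\tau\ll\int_0^{\infty}\min(1,ht)^2\frac{(E(t)-1)^2}{t^2}\dd t\ll Mh .
\end{equation}
For $\xi\in\R$ and $S\subseteq\R$ let
\[ \begin{split} \omega(\xi,h)^2&=\frac{1}{h^2}\int_{\xi-h}^{\xi+h}\int_{\xi-h}^{\xi+h}|H(\tau)-H(\tau')|^2\dd\tau'\dd\tau,\\ \mathcal{E}(S)&=\sum_h\frac{1}{h^2}\int_S\int_{\tau-2h}^{\tau+2h}|H(\tau)-H(\tau')|^2\dd\tau'\dd\tau . \end{split} \]
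By \eqref{planch} we have
\begin{equation}\label{energy}
\omega(\xi,h)^2\ll M,\qquad\mathcal{E}(\R)\ll ML .
\end{equation}
Let $I,I'$ be closed intervals containing $\xi$, with $2^{-20L}\le|I|\le|I'|\le1$. Comparing the means of $H$ on the successive intervals $[\xi-h,\xi+h]$ we get
\begin{equation}\label{chain}
|H_I-H_{I'}|\ll\sum_{|I|\le h<2|I'|}\omega(\xi,h).
\end{equation}

By \eqref{energy} and the pigeonhole principle there is a $Q\in[2^{3L},2^{4L}]$ such that
\begin{equation}\label{Q}
\mathcal{E}\left([QL^{-5},QL]\right)\ll M\log L .
\end{equation}
Partition $\mathbb{T}$ into $O(Q^2)$ arcs, each of $\sigma$-measure between $\frac12Q^{-2}$ and $Q^{-2}$. From now on the word arc refers to a member of this partition. In each arc $A$ choose a point $u_A$ for which $e(u_A)$ has irrational slope, and write $x_A$, $e_A$, $a_k(A)$, $b_k(A)$ for the values at $u_A$. Then
\begin{equation}\label{straight}
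b_k(u)=b_k(A)+O\left(|k|Q^{-2}\right)\qquad(u\in A).
\end{equation}
The continued fraction of the slope of $e_A$ provides pairwise linearly independent vectors $k_1,k_2,\ldots\in\Z^2$ of nondecreasing length, with $|k_1|\ll1$, such that
\[ \det(k_i,k_{i+1})=\pm1,\qquad|b_{k_i}(A)|\asymp\frac{1}{|k_{i+1}|},\qquad a_{k_i}(A)\ge0 . \]
We call them the convergents of $A$. Only $O(1)$ of them have length in any interval $[y,2y]$.

For $\log L\le\lambda\le10L$ let $\mathcal{A}(\lambda)$ be the set of arcs with $s(A)\ge2^{-\lambda}$, and let
\[ X=X(\lambda)=\lambda M^{1/2}\log L\le L^2 . \]
Every $A\in\mathcal{A}(\lambda)$ contains a subinterval of $s$-measure $2^{-\lambda}$ which contains $u_A$. If $a_k\asymp|k|$ and $|b_k|\le\beta=o(1)$ on $A$, then by \eqref{ode} this subinterval shows that
\begin{equation}\label{peak}
P_I\gg\frac{1}{\beta|k|},\qquad\text{where } I=\left[a_k(A)-\beta2^{-\lambda},\,a_k(A)+\beta2^{-\lambda}\right].
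\end{equation}
The implied constant here does not depend on $B$. Our first lemma says that long arcs have poorly approximable slopes.

\begin{lemma}\label{lemma6}
If $A\in\mathcal{A}(\lambda)$, $k\in\Z^2$ and $0<|k|\le Q/X$, then $|k|\,|b_k(A)|\ge1/X$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lemma6}:} Otherwise \eqref{straight} gives $b_k\ll1/(X|k|)$ on $A$. Changing the sign of $k$ if necessary, we have $a_k\asymp|k|$ on $A$. By \eqref{peak} there is an interval $I$ centered at $a_k(A)$, of length $\asymp2^{-\lambda}/(X|k|)$, with $P_I\gg X$. Let $I'$ be the concentric interval of length $c/|k|$, where $c>0$ is a small constant. Theorem \ref{theorem3} gives $P_{I'}\ll1$, and then $|H_I-H_{I'}|\gg X$. On the other hand, the sum in \eqref{chain} has $O(\lambda)$ terms, each $O(M^{1/2})$. This contradicts the choice of $X$.
\done

Next, we show that there are few long arcs.

\begin{lemma}\label{lemma7}
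We have $|\mathcal{A}(\lambda)|\ll\lambda^5M^{7/2}(\log L)^5$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lemma7}:} For $A\in\mathcal{A}(\lambda)$ let $p_1,p_2$ be the last two convergents of length at most $Q$. By Lemma \ref{lemma6},
\[ |p_2|\gg Q/X,\qquad|p_1|\gg|p_2|/X . \]
We also have $b_{p_2}(A)\ll1/Q$, and \eqref{straight} gives $b_{p_i}\ll1/|p_i|$ on $A$. Let $\xi_i(A)=a_{p_i}(A)\asymp|p_i|$ for $i=1,2$.

Let $\xi$ be one of these points. By \eqref{peak} we have $P_I\ge c_1$ for an interval $I$ centered at $\xi$ of length $\asymp2^{-\lambda}/\xi$, where $c_1>0$ is independent of $B$. By Theorem \ref{theorem3} (i) we have $P_{I'}\le c_1/4$ for the concentric interval of length $C/\xi$, if the constant $C$ is large in terms of $B$. As $B$ is large, Theorem \ref{theorem3} (ii) gives $|H_I-H_{I'}|\ge c_1/2$. Hence by \eqref{chain} and the Cauchy--Schwarz inequality
\[ \sum_{h<2C/\xi}\omega(\xi,h)^2\gg\frac1\lambda . \]
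Among all the points $\xi_i(A)$ choose a maximal subset in which any two satisfy $|\xi-\xi'|\ge1/\xi+1/\xi'$. For each $h$, the intervals $[\xi-h,\xi+h]$ with $\xi$ in this subset and $h<2C/\xi$ have bounded overlap, and they lie in $[QL^{-5},QL]$. By \eqref{Q} the subset has $O(\lambda M\log L)$ elements. We can therefore divide $\mathcal{A}(\lambda)$ into $O((\lambda M\log L)^2)$ classes, such that any two arcs $A,A'$ of the same class satisfy
\[ \xi_i(A')=\xi_i(A)+O\left(1/\xi_i(A)\right)\qquad(i=1,2). \]

It remains to show that a class has $O(X^3)$ members. Fix $A$, and let $A'$ be in its class, with last convergents $p_1',p_2'$. Then $|p_i'|\asymp|p_i|$. Let $U\in\mathrm{GL}_2(\Z)$ be defined by $Up_i=p_i'$. For $i=1,2$ we have
\[ \langle p_i,U^Tx_{A'}-x_A\rangle\ll\frac{1}{|p_1|},\qquad\langle p_i,U^Te_{A'}\rangle\ll\frac{1}{|p_1|}. \]
The inverse of the matrix with rows $p_1,p_2$ has norm $O(|p_2|)$. Hence $U^Tx_{A'}$ and $U^Te_{A'}$ are $O(X)$, and so are the entries of $U$. There are $O(X^2)$ such matrices in $\mathrm{GL}_2(\Z)$, because the longer row leaves $O(1)$ choices for the other one. Once $U$ is given, so is $p_2'$. The relation $\langle p_2',e_{A'}\rangle\ll1/Q$ then determines the direction of $\pm e_{A'}$ up to an angle of $O(XQ^{-2})$, which leaves $O(X)$ choices for $A'$.
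\done

Let
\[ \Lambda=M(\log L)^4,\qquad N=L^{4/9},\qquad G=N(\log L)^3, \]
and note that $GN=o(L)$. For the rest of the proof $20\log_2L\le\lambda\le\Lambda$. Since $17/40<4/9$, Lemma \ref{lemma7} gives $|\mathcal{A}(\lambda)|\le N$. It also gives $|\mathcal{A}(10L)|\le L^6$, and therefore
\begin{equation}\label{dust}
\sum_{A\notin\mathcal{A}(\lambda)}s(A)\ll L^62^{-\lambda}+Q^22^{-10L}\ll L^62^{-\lambda}.
\end{equation}
In particular, $\mathcal{A}(\lambda)$ is not empty. In the present range $X\le L$, so by Lemma \ref{lemma6}
\begin{equation}\label{dioph}
|k|\,|b_k(A)|\ge\frac1L\qquad\left(A\in\mathcal{A}(\lambda),\ k\in\Z^2,\ 0<|k|\le Q/L\right).
\end{equation}

We now make the notion of a ramp precise. Let $A,A'\in\mathcal{A}(\lambda)$. We say that a convergent $k$ of $A$ is \emph{disturbed by $A'$}, if there is a $k'\in\Z^2$ such that
\begin{equation}\label{disturbed}
|a_{k'}(A')-a_k(A)|\le\frac{L^2}{|k|},\qquad2|b_k(A)|\le|b_{k'}(A')|\le\frac{L}{|k|}.
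\end{equation}
We call $k$ \emph{undisturbed}, if it is disturbed by no member of $\mathcal{A}(\lambda)$. By a \emph{block} we mean an interval $[Y,2^GY]\subseteq[2^L,2^{2L}]$. By \eqref{dioph}, every $A\in\mathcal{A}(\lambda)$ has $\gg G/\log L$ convergents with length in a given block.

\begin{lemma}\label{lemma8}
For every block there is an $A\in\mathcal{A}(\lambda)$ such that at least half of its convergents with length in the block are undisturbed.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lemma8}:} Suppose not. Then for each $A\in\mathcal{A}(\lambda)$ there is an $A'\in\mathcal{A}(\lambda)$ which disturbs a set $\mathcal{K}$ of $\gg(\log L)^2$ convergents of $A$ in the block $[Y,2^GY]$. For each $k\in\mathcal{K}$ choose a $k'$ as in \eqref{disturbed}.

Take two members of $\mathcal{K}$. Their determinant $D$ is a nonzero integer, and computing it in the coordinates $a,b$ of $A$ gives $D\ll2^G$. Let $U$ be the matrix which sends $k$ to $k'$ for these two vectors. Then $DU$ is integral. Write
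\[ a_{Uy}(A')=(1+\alpha)a_y(A)+\beta b_y(A),\qquad b_{Uy}(A')=\gamma a_y(A)+\delta b_y(A) \]
for $y\in\R^2$. From \eqref{disturbed} and Cramer's rule we obtain
\begin{equation}\label{cramer}
\alpha,\gamma\ll L^2Y^{-2},\qquad\beta,\delta\ll L^22^G .
\end{equation}
For any $k\in\mathcal{K}$, \eqref{disturbed} and \eqref{cramer} show that the integral vector $D(k'-Uk)$ has length at most $2^{O(G)}/Y<1$. Hence $k'=Uk$ for all $k\in\mathcal{K}$.

We claim that $|\det U|>1$. Since $\det U=(1+\alpha)\delta-\beta\gamma=\delta+o(1)$, we would otherwise have $|\delta|\le3/2$. Then \eqref{disturbed} and \eqref{dioph} would give
\[ \frac{1}{2L|k|}\le\frac{|b_k(A)|}{2}\le|\gamma|\,a_k(A)\le\frac{2L}{|k|}\qquad(k\in\mathcal{K}). \]
As $a_k(A)\asymp|k|$, the lengths of any two members of $\mathcal{K}$ would have ratio $O(L)$. This implies $|\mathcal{K}|\ll\log L$, which is false.

Let $n_A$ be the vector with $\langle n_A,x_A\rangle=1$ and $\langle n_A,e_A\rangle=0$. It is $e_A$ rotated by $-\pi/2$. By \eqref{cramer} the entries of $U$ are at most $2^{O(G)}$ in absolute value, and
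\[ Un_A=n_{A'}+O\left(L^2Y^{-2}\right). \]
The map $A\mapsto A'$ has a cycle of length at most $N$. Let $A$ lie on this cycle, and let $V$ be the product of the matrices $U$ around it, starting from $A$. Then $|\det V|>1$, so $V$ is not the identity. The entries of $V$ and their common denominator are at most $2^{O(GN)}=2^{o(L)}$, and $|Vn_A-n_A|\le2^{o(L)}Y^{-2}$. Clearing the denominators in a nonzero row of $V-\mathrm{Id}$ we find a nonzero $z\in\Z^2$ with
\[ |z|\le2^{o(L)},\qquad|\langle z,n_A\rangle|\le2^{o(L)}Y^{-2}. \]
If $k$ is $z$ rotated by $\pi/2$, then $b_k(A)=\langle z,n_A\rangle$. Since $Y\ge2^L$, this contradicts \eqref{dioph}.
\done

An undisturbed convergent produces a jump in $H$.

\begin{lemma}\label{lemma9}
Let $k$ be an undisturbed convergent of some $A\in\mathcal{A}(\lambda)$, of length $q\in[2^L,2^{2L}]$. Then there is a $\xi\asymp q$ such that
\[ \sum_{L^{-2}\le2^{\lambda}qh<2L^7}\omega(\xi,h)^2\gg\frac{1}{\log L}. \]
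\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lemma9}:} Let $\xi_0=a_k(A)$ and $W=[\xi_0-L/q,\,\xi_0+L/q]$. Consider the pairs $A'\in\mathcal{A}(\lambda)$, $k'\in\Z^2$ for which $a_{k'}\in W$ and $|b_{k'}|\le2B$ at some point of $A'$. No other pair with $A'\in\mathcal{A}(\lambda)$ contributes to $P$ on $W$. For such a pair $|k'|\asymp q$. Writing $b'=b_{k'}(A')$, we have $|b'|\gg1/(Lq)$ by \eqref{dioph}, and thus $b_{k'}=(1+o(1))b'$ on $A'$ by \eqref{straight}. Consequently $a_{k'}$ maps $A'$ monotonically onto an interval of length $\asymp s(A')|b'|$. The contribution of the pair to $P$ has density $\ll1/(q|b'|)$ on this interval, and $\asymp1/(q|b'|)$ if $|b'|\le1/2$.

First take the pairs with $|b'|>L/q$. Each has density $O(1/L)$. For a given $A'$, only $O(B^2)$ of the intervals can contain a given point. Their total density is therefore $O(N/L)=o(1)$.

For the remaining pairs $|b'|\le L/q$, and hence $a_{k'}(A')-\xi_0\ll L/q$. Since $k$ is undisturbed, it follows that $|b'|<2|b_k(A)|\ll1/q$. Each of these pairs has density at least some $c_2>0$, independent of $B$, on an interval of length $\gg2^{-\lambda}/(Lq)$. There is at most one such $k'$ for each $A'$, because the difference of two would be a nonzero integral vector of length $o(1)$. Thus we have at most $N$ intervals, of total length $O(1/q)$. The pair $(A,k)$ is among them, so one of the intervals contains $\xi_0$.

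It follows that these intervals leave a gap of length at least $1/q$ in $[\xi_0,\xi_0+L/q]$, which begins at the right endpoint $\xi$ of one of them. Let
\[ I=\left[\xi-\frac{2^{-\lambda}}{L^2q},\,\xi\right],\qquad I'=\left[\xi,\,\xi+\frac{L^72^{-\lambda}}{q}\right]. \]
Then $P_I\ge c_2$, while the interior of $I'$ lies in the gap. By \eqref{dust} and Theorem \ref{theorem3} (i), the arcs outside $\mathcal{A}(\lambda)$ contribute $O(1/L)$ to $P_{I'}$. Hence $P_{I'}=o(1)$. As $B$ is large, Theorem \ref{theorem3} (ii) gives $|H_I-H_{I'}|\ge c_2/2$. The sum in \eqref{chain} has $O(\log L)$ terms, so the lemma follows from the Cauchy--Schwarz inequality.
\done

We can now finish the proof of Theorem \ref{theorem4}. Let $\lambda$ run through the positive multiples of $20\log_2L$ up to $\Lambda$, and fix $\gg L/G$ disjoint blocks. For each $\lambda$ and each block choose an arc as in Lemma \ref{lemma8}, and apply Lemma \ref{lemma9} to its undisturbed convergents in that block. Altogether we get
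\[ \gg\frac{\Lambda}{\log L}\cdot\frac{L}{\log L} \]
inequalities, which we add up.

For a fixed $h$, the intervals $[\xi-h,\xi+h]$ which occur have bounded overlap. Indeed, if one of them contains a given point $\tau$, then $q\asymp\tau$. This leaves $O(1)$ possibilities for $\lambda$ by the range of summation in Lemma \ref{lemma9}, then $O(1)$ possibilities for the block, and finally $O(1)$ possibilities for the convergent. Therefore
\[ \mathcal{E}(\R)\gg\frac{\Lambda L}{(\log L)^3}=ML\log L , \]
which contradicts \eqref{energy} if $L$ is large enough.
\done

\noindent\textbf{Proof of Theorem \ref{theorem5}:} Let $\eta\in\{1,-1\}$ and $0<\varepsilon<1$, and suppose that $\eta E(t)\le\varepsilon\log t$ for all large $t$. We shall reach a contradiction if $\varepsilon$ is small in terms of $K$. Implied constants will not depend on $\varepsilon$. Let $L$ be an integer, sufficiently large in terms of $K$ and $\varepsilon$, and let $T=4^L$.

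Let $\psi_n$ be the $n$-fold convolution of the characteristic function of $[-\frac12,\frac12]$, and write $\psi=\psi_4$. Then $\hat\psi(t)=(\sin\pi t/\pi t)^4\ge0$. For $\tau\in T^{-1}\Z$ let
\[ J(\tau)=\frac{8\pi^2}{T}\int_0^{\infty}E(t)\hat\psi(t/T)\cos(2\pi\tau t)\dd t . \]
The last assertion of Theorem \ref{theorem2} gives $J(0)=O(1)$. Let $R(t)=\sum_{\tau}r(\tau)\cos(2\pi\tau t)$ be a nonnegative trigonometric polynomial of period $T$ and mean $1$. Integrating our assumption against $R(t)\hat\psi(t/T)$, period by period, we get
\begin{equation}\label{onesided}
\eta\sum_{\tau}r(\tau)J(\tau)\le C\varepsilon L
\end{equation}
with a constant $C$. The choice $R(t)=1\pm\cos(2\pi\tau t)$ shows that
\begin{equation}\label{Jbound}
J(\tau)\ll\varepsilon L .
\end{equation}

Since $|E|=2\max(\eta E,0)-\eta E$ and $J(0)=O(1)$, we also have $\int_0^{T/2}|E(t)|\dd t\ll TL$. This rules out sides of rational slope. Indeed, such a side makes $E$ jump upward by $\gg t$ at all large $t$ in an arithmetic progression. As $E(t)+\area(K)t^2$ is nondecreasing, we would have $|E|\gg t$ on an interval of length $\gg1$ before or after each jump.

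We may thus use \eqref{vertex}. As $c_v(-k)=c_v(k)$, for $\tau\ge1$ it gives
\begin{equation}\label{Jmu}
J(\tau)=\int\psi(T(y-\tau))\dd\mu(y),
\end{equation}
where $\mu$ is the sum of the point masses $c_v(k)$ placed at $\langle k,v\rangle$. Call such a term \emph{large} if $|\langle k,e\rangle|\le1$ for one of the two sides at $v$, and \emph{small} otherwise. At least one of $|\langle k,e^{\pm}\rangle|$ is $\gg|k|$. Hence for $\tau\ge1$ the absolute values of the small terms in $[\tau,\tau+1]$ add up to
\begin{equation}\label{small}
\ll\sum_{j=1}^{\infty}\frac{1}{j(\tau+j)}\ll\tau^{-1/2}.
\end{equation}
By a \emph{triple} we mean a side, one of its endpoints $v$, and a nonzero $k\in\Z^2$. For a triple we write $a=\langle k,v\rangle$ and $b=\langle k,e\rangle$, where $e$ belongs to the side. A large term comes from a triple with $|b|\le1$, and for $a>0$ it is $O(1/(a|b|))$.

\begin{lemma}\label{lemma10}
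There is a constant $a_0$ with the following property. For every triple with $a_0\le a\le T$ and $a|b|\le1$ there is a $\tau\in T^{-1}\Z$ such that $|\tau-a|\le2$ and
\[ |J(\tau)|\gg\min\left(\frac{1}{a|b|},\frac Ta\right). \]
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lemma10}:} Consider a side from $v'$ to $v''=v'+\ell e'$ and a vector $k'$ with $|\langle k',e'\rangle|\le1$. Put $a'=\langle k',v'\rangle$, $b'=\langle k',e'\rangle$ and $a''=a'+\ell b'$. There are $O(1)$ such pairs for which the interval between $a'$ and $a''$ meets $[a-3,a+3]$. By \eqref{cv}, the two terms of $\mu$ belonging to the pair are
\[ c_{v'}(k')=\frac{1}{a'b'}+O(a^{-2}),\qquad c_{v''}(k')=-\frac{1}{a''b'}+O(a^{-2})=-\frac{1}{a'b'}+O(a^{-2}). \]
Up to the error terms, they are the jumps of the function which equals $1/(a'|b'|)$ between $a'$ and $a''$ and vanishes elsewhere. Let $F$ be the sum of these functions. It is a nonnegative step function with $O(1)$ jumps and with integral $O(1/a)$. Because of the given triple, $F\gg1/(a|b|)$ on an interval of length $\asymp|b|$ with endpoint $a$. By \eqref{small}, the total variation of $\mu-\mathrm{d}F$ on $[a-3,a+3]$ is $O(a^{-1/2})$.

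For $z\in T^{-1}(\Z+\frac12)$ let $\bar F(z)=T\int\psi_3(T(y-z))F(y)\dd y$. Since $\psi_3\gg1$ on $[-1,1]$, there is a $z$ with $|z-a|\le1$ and $\bar F(z)\gg\min(1/(a|b|),T/a)$. Since the integral translates of $\psi_3$ add up to $1$, there is also a $z$ with $|z-a|\le1$ and $\bar F(z)\ll1/a$. Finally, $\psi'(y)=\psi_3(y+\frac12)-\psi_3(y-\frac12)$, and so
\[ \bar F\left(\tau+\frac{1}{2T}\right)-\bar F\left(\tau-\frac{1}{2T}\right)=\int\psi(T(y-\tau))\dd F(y). \]
Only $O(1)$ of these differences are nonzero. If $a_0$ is large, then one of them, with $|\tau-a|\le2$, has absolute value $\gg\min(1/(a|b|),T/a)\ge1$. By \eqref{Jmu} it equals $J(\tau)+O(a^{-1/2})$.
\done

We may assume that $a_0\ge4$. Let $S$ be the sum of $1/(a|b|)$ over the triples with $a_0\le a\le2^{L+1}$ and $a|b|\le1$. By Lemma \ref{lemma10} and \eqref{Jbound}, every term of $S$ is $O(\varepsilon L)$, and the minimum in Lemma \ref{lemma10} is $1/(a|b|)$ for these triples.

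For a fixed side and endpoint, let $n_m$ be the number of $k\in\Z^2$ with $|a|\le2^m$ and $|b|\le2^{-m}$. Minkowski's convex body theorem gives $n_m\ge3$. A vector $k$ with $|a|\ge a_0$ is counted only if $|ab|\le1$, and then for at most $1+\log_2(1/|ab|)$ values of $m$. The nonzero $k$ with $|a|<a_0$ are counted $O(1)$ times in total over all $m\ge0$. Hence
\begin{equation}\label{S}
L\ll\sum_{m=0}^Ln_m\ll S .
\end{equation}

Let $J_j$ be the maximum of $|J(\tau)|$ over $2^j\le\tau<2^{j+1}$. Multiplying $k$ by $l$ divides $1/(a|b|)$ by $l^2$, so the triples with a primitive $k$ contribute $\gg S$ to $S$. There are $O(1)$ of these with $a$ in any dyadic interval, since a symmetric convex set of bounded area contains a bounded number of primitive lattice points. In particular, those with $a>2^{L-1}$ contribute $O(\varepsilon L)$, which by \eqref{S} is negligible if $\varepsilon$ is small. Lemma \ref{lemma10} now gives $\sum_{j=1}^{L-1}J_j\gg S$. Restricting $j$ to a suitable residue class modulo $3$, we find $\tau_1,\dots,\tau_n\in T^{-1}\Z\cap[2,2^L]$ such that
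\begin{equation}\label{main}
\tau_{i+1}\ge4\tau_i,\qquad\sum_{i=1}^n|J(\tau_i)|\gg S .
\end{equation}

Let $0<\beta\le1/4$, let $\eta_i$ be the sign of $\eta J(\tau_i)$ (with $\eta_i=1$ if it vanishes), and consider the Riesz product
\[ R(t)=\prod_{i=1}^n\left(1+2\beta\eta_i\cos(2\pi\tau_it)\right)=\sum_{\theta\in\{0,1,-1\}^n}\pm\beta^{\|\theta\|}\cos(2\pi\tau_{\theta}t). \]
Here $\|\theta\|=\sum_i|\theta_i|$ and $\tau_{\theta}=\sum_i\theta_i\tau_i$. Different $\theta$ give frequencies at distance at least $2/3$. If $i$ is the last index with $\theta_i\ne0$, then $\frac23\tau_i\le|\tau_{\theta}|\le\frac43\tau_i$. In particular, $R$ has mean $1$, and \eqref{onesided} yields
\begin{equation}\label{riesz}
2\beta\sum_{i=1}^n|J(\tau_i)|\le\sum_{\|\theta\|\ge2}\beta^{\|\theta\|}|J(\tau_{\theta})|+O(\varepsilon L).
\end{equation}

To estimate the sum on the right we may assume $\tau_{\theta}>0$, and use \eqref{Jmu}. By \eqref{small}, the small terms of $\mu$ contribute
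\[ \ll\sum_{i=1}^n(1+2\beta)^i\tau_i^{-1/2}\ll1 . \]
Let $\rho(y)=\beta^{\|\theta\|}$ if $|y-\tau_{\theta}|\le2/T$ for a (necessarily unique) $\theta$ with $\|\theta\|\ge2$, and let $\rho(y)=0$ otherwise. The large terms contribute $\ll1+\sum\rho(a)/(a|b|)$, where the sum is over the triples with $a_0\le a<2^{L+1}$ and $|b|\le1$. The triples with $a|b|\le1$ contribute at most $\beta^2S$. We group the others by their side and endpoint, and by the integers $j,m$ for which
\[ 2^j\le a<2^{j+1},\qquad2^{-m-1}<|b|\le2^{-m}. \]
Then $0\le m\le j\le L$ and $1/(a|b|)\ll2^{m-j}$.

Cut $[2^j,2^{j+1})$ into $2^{j-m}$ intervals $I$ of length $2^m$. By taking differences of vectors whose $b$ has the same sign, we see that at most $2n_m$ triples of the group have $a\in I$. We claim that
\begin{equation}\label{spread}
\sum_I\max_I\rho\ll\min\left(\beta^22^{j-m},\,2^{(j-m)/2}\right).
\end{equation}
The first bound is clear. For the second, take an $I$ with $\max_I\rho>0$, and a $\theta$ which gives this maximum. It involves only indices with $\tau_i\le2^{j+2}$. Let $\theta'$ be obtained from $\theta$ by replacing the coordinates with $\tau_i<2^m$ by $0$. Then $\beta^{\|\theta\|}\le\beta^{\|\theta'\|}$ and $|\tau_{\theta}-\tau_{\theta'}|\le2^{m+1}$, so each $\theta'$ arises from $O(1)$ intervals. There are at most $(j-m)/2+2$ indices with $2^m\le\tau_i\le2^{j+2}$. Hence the sum of $\beta^{\|\theta'\|}$ is at most $(1+2\beta)^{(j-m)/2+2}$, which proves \eqref{spread}.

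Using \eqref{spread} and \eqref{S}, the sum on the right of \eqref{riesz} is
\[ \ll1+\beta^2S+S\sum_{d=0}^{\infty}\min\left(\beta^2,2^{-d/2}\right)\ll1+S\beta^2\log\frac1\beta , \]
with implied constants independent of $\beta$. By \eqref{main}, the left hand side of \eqref{riesz} is $\gg\beta S$. Choosing $\beta$ to be a small constant depending only on $K$, we obtain $S\ll\varepsilon L$. For small $\varepsilon$ this contradicts \eqref{S}.
\done

\end{document}
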